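\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\Car}{\mathrm{Car}}
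\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf\Large Singular Integral Characterizations of the Hardy Space $H^1$ on Spaces of Homogeneous Type
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B30; Secondary 42B20, 42C40, 30L99.\endgraf
{\it Key words and phrases.} space of homogeneous type, Hardy space, Fefferman--Stein decomposition, Calder\'on--Zygmund operator, wavelet, Carleson condition.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small{\bf Abstract}\quad
Let $(X,d,\mu)$ be a space of homogeneous type of infinite measure. We determine when $H^1(X)$ is characterized by the integrability of finitely many singular integrals or, equivalently, when $\BMO(X)$ has a Fefferman--Stein decomposition. This happens exactly when the places and scales at which $X$ looks like a two-point space satisfy a Carleson packing condition. Two real Calder\'on--Zygmund operators then suffice, and the number two is optimal. Under the reverse doubling condition, a single antisymmetric operator with square $-I$ suffices. The starting point is the exponential localization near the new dyadic points of each scale, which He, Liu, Yang and Yuan used in place of reverse doubling.}
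\end{minipage}
\end{center}

\section{Introduction}

Much of real-variable harmonic analysis has been carried over from $\R^n$ to the spaces of homogeneous type of Coifman and Weiss \cite{CW71,CW77}. Such a space is a triple $(X,d,\mu)$. The \emph{quasi-metric} $d:X\times X\to[0,\infty)$ is symmetric, vanishes exactly on the diagonal, and satisfies $d(x,z)\le A_0[d(x,y)+d(y,z)]$. The measure $\mu$ is \emph{doubling} on the balls $B(x,r):=\{y:d(x,y)<r\}$:
$$0<\mu(B(x,2r))\le C_\mu\,\mu(B(x,r))<\infty .$$
Put $V_r(x):=\mu(B(x,r))$ and $V(x,y):=V_{d(x,y)}(x)$. An \emph{atom} is a function of integral zero, supported in a ball $B$ and bounded by $1/\mu(B)$. The \emph{Hardy space} $H^1(X)$ consists of the sums of atoms with summable coefficients, and its dual is $\BMO(X)$ modulo constants \cite{CW77}.

A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(X)$ such that $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ almost everywhere off the support of $f$, whenever $f$ is bounded with bounded support. The kernel is required to satisfy, for some $s>0$,
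\begin{equation}\label{cz}
|K(x,y)|\le\frac C{V(x,y)},\quad
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\left[\frac{d(x,x')}{d(x,y)}\right]^s\frac C{V(x,y)}
\end{equation}
when $x\ne y$ and $d(x,x')\le d(x,y)/(2A_0)$. Such an operator maps $H^1(X)$ into $L^1(X)$, so its transpose $T^t$ maps $L^\infty(X)$ into $\BMO(X)$.

Hardy spaces were first defined by means of conjugate functions. By the work of Stein and Weiss \cite{SW} and of Fefferman and Stein \cite{FS}, an integrable function lies in $H^1(\R^n)$ precisely when its Riesz transforms $R_jf$ are integrable. Dually, every function in $\BMO(\R^n)$ equals $g_0+\sum R_jg_j$ with bounded $g_j$. Janson \cite{J} found a necessary condition for a system of homogeneous Fourier multipliers to have this property, and Uchiyama \cite{U} proved it sufficient. There are similar results for local fields and for martingales on homogeneous trees \cite{CT,J}, for homogeneous groups (Christ and Geller \cite{CG}), and for products of stratified groups \cite{CFLY}. All these settings are self-similar, and the proofs use this.

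On a general space of homogeneous type, $H^1$ has by now been described by wavelets \cite{FY} and by maximal and Littlewood--Paley functions \cite{HHLLYY}; see also the recent monograph \cite{ZAYYY}. The description by singular integrals has been missing. To our knowledge, the following question has been open even for Ahlfors regular spaces: \emph{are there Calder\'on--Zygmund operators $T_1,\dots,T_m$ such that}
\begin{equation}\label{char}
\|f\|_{H^1}\le C\Big(\|f\|_{L^1}+\sum_{j=1}^m\|T_jf\|_{L^1}\Big)\qquad\text{\emph{for all} } f\in H^1(X)\,?
\end{equation}

We answer this question for every $X$ of infinite measure. Call $Q\subset X$ a \emph{doublet of order $R$} if $0<\diam Q<\infty$ and $Q$ is the union of two sets $Q_+$ and $Q_-$ with
$$\diam Q_\pm\le R^{-1}\diam Q\qquad\text{and}\qquad\dist(Q,X\setminus Q)\ge R\diam Q .$$
For large $R$, this says that $X$ looks like a pair of points near $Q$, over a long range of scales. A family $\cD$ of sets is a \emph{Carleson family} if there is a constant $A$ such that
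\begin{equation}\label{carl}
\sum_{Q'\in\cD,\ Q'\subset Q}\mu(Q')\le A\mu(Q)\qquad\text{for all }Q\in\cD .
\end{equation}
Our results are as follows.
\begin{enumerate}
\item Some finite system satisfies \eqref{char} if and only if the doublets of large order form a Carleson family. In that case two real operators suffice, and an F.~and M.~Riesz theorem holds (Theorem \ref{main}).
\item There is a non-atomic ultrametric space on which no finite system works, and another on which two real operators work but one does not (Theorem \ref{examples}).
\item Suppose that there is a constant $C_1$ such that
\begin{equation}\label{up}
B(x,r)\ne\{x\}\quad\Longrightarrow\quad B(x,C_1r)\ne B(x,r).
\end{equation}
Then one real operator $\cH$ with $\cH^t=-\cH$ and $\cH^2=-I$ suffices (Theorem \ref{hilbert}). Condition \eqref{up} holds under reverse doubling, on connected spaces and on connected graphs. It also holds on every $X$ once $d$ is replaced by the measure distance (Corollary \ref{normal}).
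\end{enumerate}

Our method comes from the article \cite{HLYY} of He, Liu, Yang and Yuan on Calder\'on reproducing formulae. Building on the wavelets of Auscher and Hyt\"onen \cite{AH}, they singled out the property that makes reverse doubling unnecessary: a kernel of scale $\delta^k$ should decay exponentially away from the set $\cY^k$ of dyadic points that are new at that scale. They combined it with Coifman's device \cite{DJS} of splitting off a small remainder. We use the first idea to see that any operator which exchanges nearby wavelets satisfies \eqref{cz}. The question then becomes one about the sets $\cY^k$: can each of their points be paired with a neighbor? Where it can, we rotate the pair by a right angle, as in Janson's martingale transforms \cite{J} and the dyadic Hilbert transform of Domelevo and Petermichl \cite{DP}. The resulting operator is inverted up to a small remainder by Uchiyama's construction of unimodular functions \cite{U}.

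The difficulty lies in the points that have no neighbor, which can occur only when reverse doubling fails. Each of them produces a doublet. On the Haar function of a doublet, every Calder\'on--Zygmund operator acts almost as a scalar, apart from paraproduct terms. If there are few doublets, we choose these scalars so that a convexity argument, in the spirit of \cite{CT,J}, applies. If there are many, we select doublets on which the scalars nearly agree and the paraproducts are negligible, and we test \eqref{char} on a Riesz product. This step uses the condensation argument familiar from \cite{GG,M}, and it follows Janson's use of real eigenvectors.

We assume throughout that $\mu$ is Borel regular, that balls are Borel sets and that $\mu(X)=\infty$. Point masses are allowed. By \cite{MS}, some power $d^a$, $a\in(0,1]$, is comparable to a metric. Passing to this metric preserves $H^1$, $\BMO$, the class of Calder\'on--Zygmund operators and \eqref{up}. It changes the order of a doublet only from $R$ to about $R^a$. \emph{We therefore assume in all proofs that $d$ is a metric.}

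Section \ref{s2} collects facts on wavelets and doublets and relates the two. Section \ref{s3} introduces our operators and proves the lower bounds for them. Section \ref{s4} establishes the obstruction. The main theorems are stated and proved in Section \ref{s5}.

As for notation, $A\ls B$ means $A\le CB$ with a harmless constant $C$, and $A\sim B$ means $A\ls B\ls A$. We write $\av fE$ for the average of $f$ over $E$, $\langle f,g\rangle$ for $\int fg\,d\mu$, and $\|f\|_p$ for the norm in $L^p(X)$. An operator is \emph{real} if it preserves real-valued functions.

\section{Wavelets and doublets}\label{s2}

Section \ref{s21} recalls the wavelets of \cite{AH}, and Section \ref{s22} records the elementary properties of doublets. Section \ref{s23} connects them through a graph.

\subsection{Wavelets and the space $H^1(X)$}\label{s21}

Fix a small $\delta\le10^{-3}$. As in \cite{AH}, choose sets $\cX^k\subset\cX^{k+1}$, $k\in\Z$, such that $\cX^k$ is $\delta^k$-separated and $d(x,\cX^k)<2\delta^k$ for all $x\in X$. Put
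$$\cY^k:=\cX^{k+1}\setminus\cX^k,\qquad\Lambda_k:=\{k\}\times\cY^k,\qquad\Lambda:=\bigcup_k\Lambda_k .$$
For $\la=(k,y)$, write $k_\la:=k$, $y_\la:=y$ and $V_\la:=V_{\delta^k}(y)$. For a sequence $b=(b_\la)_{\la\in\Lambda}$, let
$$\|b\|_{\Car}^2:=\sup_{x\in X,\,r>0}\frac1{V_r(x)}\sum_{\delta^{k_\la}\le r,\ y_\la\in B(x,r)}|b_\la|^2V_\la .$$Note that $|b_\la|\le\|b\|_{\Car}$.

\begin{theorem}[{\cite[Theorems 7.1 and 11.4, Lemmas 8.3 and 10.1]{AH}}]\label{AH}
There are $\eta\in(0,1]$, $\gamma>0$ and a real orthonormal basis $\{\psi_\la\}_{\la\in\Lambda}$ of $L^2(X)$ with the following properties.
\begin{enumerate}
\item The functions $\phi_\la:=V_\la^{1/2}\psi_\la$ have integral zero. For $\la\in\Lambda_k$ and $0<d(x,x')\le\delta^k$,
\begin{equation}\label{wav}
|\phi_\la(x)|\ls e^{-3\gamma d(x,y_\la)/\delta^k},\qquad
|\phi_\la(x)-\phi_\la(x')|\ls\left[\frac{d(x,x')}{\delta^k}\right]^\eta e^{-3\gamma d(x,y_\la)/\delta^k}.
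\end{equation}
\item The orthogonal projection $P_k$ onto the span of the $\psi_\la$ with $k_\la<k$ has a symmetric kernel with $\int P_k(x,y)\,d\mu(y)=1$ and $|P_k(x,y)|\ls V_{\delta^k}(y)^{-1}e^{-\gamma d(x,y)/\delta^k}$.
\item The map $g\mapsto(\langle g,\phi_\la\rangle/V_\la)_\la$ is an isomorphism of $\BMO(X)/\C$ onto the space of sequences with finite norm $\|\cdot\|_{\Car}$.
\item For each $c>0$, $\displaystyle\sum_{\delta^k\ge r}V_{\delta^k}(x)^{-1}e^{-cd(x,\cY^k)/\delta^k}\ls V_r(x)^{-1}$ uniformly in $x$ and $r$.
\end{enumerate}
\end{theorem}

In \cite{AH} the norm in (iii) is defined with dyadic cubes, which is equivalent by doubling. Each $\phi_\la$ is a multiple of a molecule, so $\|\phi_\la\|_{H^1}\ls V_\la$ by \cite{CW77}. For a finite complex Borel measure $\nu$, in particular for an integrable function, define
$$\|\nu\|_*:=\sup\Big\{\sum_\la|\langle\nu,\phi_\la\rangle|\,|b_\la|:\ \|b\|_{\Car}\le1\Big\}.$$
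The next lemma is a dual form of the wavelet characterization in \cite{FY}.

\begin{lemma}\label{H1}
Finite sums of wavelets are dense in $H^1(X)$, and $\|f\|_*\sim\|f\|_{H^1}$ on $H^1(X)$. If $\|\nu\|_*<\infty$, then $\nu=f\,d\mu$ for some $f\in H^1(X)$.
\end{lemma}

\begin{proof}
Density, the bound $\|f\|_*\ls\|f\|_{H^1}$, and the reverse bound for finite sums all follow from Theorem \ref{AH}(iii) and the duality of $H^1$ and $\BMO$. The reverse bound then extends by continuity.

Let $\|\nu\|_*<\infty$. If the wavelet series of $\nu$ were not Cauchy in $\|\cdot\|_*$, there would be $\ep>0$ and disjointly supported sequences $b^{(n)}$, $n\ge1$, of norm at most $1$ with $\sum_\la|\langle\nu,\phi_\la\rangle b^{(n)}_\la|\ge\ep$. The sum of $N$ of them has norm at most $\sqrt N$, so $N\ep\le\sqrt N\|\nu\|_*$ for all $N$, which is absurd. Hence the series converges in $H^1$ to some $f$, and $\nu-f\,d\mu$ annihilates every wavelet. If $\varphi$ is Lipschitz with bounded support, then $P_n\varphi-P_{-n}\varphi$ is a uniformly convergent sum of wavelets. It tends uniformly to $\varphi$ by Theorem \ref{AH}(ii) and $\mu(X)=\infty$. Thus $\nu-f\,d\mu$ annihilates every such $\varphi$ and is zero.
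\end{proof}

\subsection{Clusters}\label{s22}

To show that two operators may be needed, we slightly generalize the notion of a doublet.

\begin{definition}
Let $q\ge2$ and $R\ge10$. A set $Q$ of diameter $r\in(0,\infty)$ is a \emph{$q$-cluster of order $R$} if $\dist(Q,X\setminus Q)\ge Rr$ and $Q$ is the union of $q$ nonempty sets, called its \emph{parts}, which have diameter at most $r/R$ and mutual distance at least $r/2$.
\end{definition}

The $2$-clusters are exactly the doublets. If $x$ lies in a part $S$ of $Q$, then $S=B(x,r/2)$ and $Q=B(x,2r)$. Hence
\begin{equation}\label{bal}
\mu(Q)\le C_0\,\mu(S),\qquad C_0:=C_\mu^2 .
\end{equation}
For a doublet we put $h_Q:=\mathbf 1_{Q_+}/\mu(Q_+)-\mathbf 1_{Q_-}/\mu(Q_-)$.

Suppose that clusters $Q'\ne Q$ meet and that $\diam Q'\le\diam Q$. Then $Q'\subset Q$. If $Q'$ met two parts of $Q$, we would have $\diam Q\le2\diam Q'$ and hence $Q\subset Q'$. So $Q'$ lies in one part of $Q$, and $\diam Q'\le R^{-1}\diam Q$.

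Consequently, any family $\cD$ of $q$-clusters of order $R$ is a forest, the parent of a member being the smallest member that strictly contains it. For $Q\in\cD$, let $\cD_n(Q)$ be the set of its descendants of generation $n$, and let $D_n(Q)$ be their union. If $\cD$ satisfies \eqref{carl}, then summing over maximal members gives
\begin{equation}\label{carl2}
\sum_{Q\in\cD,\ Q\subset E}\mu(Q)\le A\mu(E)\qquad\text{for every bounded Borel set }E .
\end{equation}
In particular, a finite union of Carleson families is a Carleson family.

\subsection{The graph of the wavelet indices}\label{s23}

Fix an integer $L\ge2$. Call distinct indices $(k,y),(k',y')\in\Lambda$ \emph{adjacent} if
$$|k-k'|\le L\qquad\text{and}\qquad d(y,y')\le\delta^{\min\{k,k'\}-L}.$$
This makes $\Lambda$ a locally finite graph. An index without neighbors is called \emph{solitary}.

\begin{lemma}\label{solitary}
Let $L$ be large. To the solitary indices $\la$ one can assign distinct doublets $Q_\la$ of order $\delta^{-L}/15$, and real numbers $\theta_\la$, such that
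$$|\theta_\la|\sim V_\la\qquad\text{and}\qquad\|\phi_\la-\theta_\la h_{Q_\la}\|_1\ls\delta^{L\eta}V_\la .$$
The implicit constants do not depend on $L$.
\end{lemma}

\begin{proof}
Let $\la=(k,y)$ be solitary. The set $\cX^{k+L+1}\setminus\cX^{k-L}$ is the union of the $\cY^{k'}$ with $|k'-k|\le L$, so it meets $B(y,\delta^{k-L})$ only in $y$. Choose $x\in\cX^k$ with $d(x,y)<2\delta^k$. Then $d(x,y)\ge\delta^{k+1}$ and $x\in\cX^{k-L}$. By separation, $x$ and $y$ are the only points of $\cX^{k+L+1}$ in $B(y,\delta^{k-L}/2)$. So every point of $Q_\la:=B(y,\delta^{k-L}/4)$ lies within $2\delta^{k+L+1}$ of $x$ or of $y$. It follows that $Q_\la$ is a doublet of the stated order, that $\delta^{k+1}\le\diam Q_\la\le3\delta^k$, and that $\mu(Q_\la)\sim V_\la$. Two indices with the same doublet would be adjacent, so the doublets are distinct.

By \eqref{wav}, the oscillation of $\phi_\la$ on each part of $Q_\la$ is $O(\delta^{L\eta})$, and the integral of $|\phi_\la|$ off $Q_\la$ is $O(\delta^{L\eta}V_\la)$. Since $\phi_\la$ has integral zero, the approximation holds with $\theta_\la:=\int_{(Q_\la)_+}\phi_\la\,d\mu$. Finally, $V_\la=\|\phi_\la\|_2^2\ls\|\phi_\la\|_1\ls V_\la$, which gives $|\theta_\la|\sim V_\la$ for large $L$.
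\end{proof}

\begin{lemma}\label{infinite}
If \eqref{up} holds and $L$ is large, then every component of $\Lambda$ is infinite.
\end{lemma}

\begin{proof}
Let $(k,y)\in\Lambda$. As $B(y,2\delta^k)\ne\{y\}$, there is $z$ with $5\delta^{k-1}\le d(y,z)<5C_1\delta^{k-1}$. The points of $\cX^{k-1}$ nearest to $y$ and to $z$ are distinct, and they lie within $(5C_1+4)\delta^{k-1}$ of each other and of $y$. If $\delta^{1-L}>5C_1+4$, they do not both belong to $\cX^{k-L}$. One of them therefore lies in $\cY^{k'}$ with $k-L\le k'\le k-2$. Thus every index has a neighbor of smaller level.
\end{proof}

A \emph{pairing} is a family of disjoint pairs of vertices, the two vertices of each pair being at graph distance at most $2$. The finite even case of the next lemma is due to Sumner \cite{Su}.

\begin{lemma}\label{pairing}
There are two pairings of $\Lambda$ which together cover all non-solitary indices. If every component is infinite, a single pairing covers $\Lambda$.
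\end{lemma}

\begin{proof}
We treat each component separately. In a finite connected graph of even order, take a rooted spanning tree and a deepest leaf. Pair this leaf with a sibling if it has one, and with its parent otherwise. Removing the pair leaves a tree, so induction gives a pairing of all vertices. An infinite component is an increasing union of finite connected subgraphs of even order. Each vertex has finitely many possible partners, so a diagonal argument gives a pairing of all its vertices. In a component of odd order at least $3$, a spanning tree has two leaves. Deleting one or the other yields two pairings that together cover the component.
\end{proof}

\section{Operators that exchange nearby wavelets}\label{s3}

In this section $L$ is fixed, and constants may depend on it. Section \ref{s31} contains the upper bounds for our operators. Sections \ref{s32} and \ref{s33} contain the lower bounds, for paired wavelets and for doublets respectively.

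\subsection{Boundedness of admissible operators}\label{s31}

Call an operator $T$ on $L^2(X)$ \emph{admissible} if $T\psi_\la=t_\la\psi_{\la'}$, where $t_\la\in[-1,1]$ and $\la\mapsto\la'$ is an involution of $\Lambda$ that moves each index a graph distance at most $2$. Then $T^t$ is admissible too. We say that $T$ \emph{rotates} $\la$ if $t_\la=-t_{\la'}=\pm1$. In this case $(T^t)^2\psi_\la=-\psi_\la$.

We have $|k_{\la'}-k_\la|\le2L$, $d(y_\la,y_{\la'})\ls\delta^{k_\la}$ and $V_{\la'}\sim V_\la$. So, after decreasing $\gamma$, we may assume that $T\phi_\la$ and $T^t\phi_\la$ satisfy \eqref{wav}.

\begin{lemma}\label{adm}
An admissible operator is a real Calder\'on--Zygmund operator and is bounded on $H^1(X)$.
\end{lemma}

\begin{proof}
The operator is a contraction on $L^2(X)$. Since $\|(b_{\la'})_\la\|_{\Car}\ls\|b\|_{\Car}$, it is bounded on $H^1(X)$ by Lemma \ref{H1}. It is the strong sum of the operators with kernels
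$$K_k(x,y):=\sum_{\la\in\Lambda_k}V_\la^{-1}\,T\phi_\la(x)\,\phi_\la(y).$$
By \eqref{wav}, doubling and the separation of $\cY^k$,
\begin{gather*}
|K_k(x,y)|\ls\mathcal K_k(x,y):=\frac1{V_{\delta^k}(x)}\exp\left\{-\gamma\,\frac{d(x,y)+d(x,\cY^k)}{\delta^k}\right\},\\
|K_k(x,y)-K_k(x',y)|\ls\left[\frac{d(x,x')}{\delta^k}\right]^\eta[\mathcal K_k(x,y)+\mathcal K_k(x',y)].
\end{gather*}
When $d(x,x')>\delta^k$, the second bound follows from the first. These are the size and regularity conditions of \cite[Definition 2.7]{HLYY}. As in \cite[Lemma 4.9]{HLYY}, we use Theorem \ref{AH}(iv) for $\delta^k\ge d(x,y)$ and doubling for the other $k$ to obtain
$$\sum_k\left[1+\frac{d(x,y)}{\delta^k}\right]^\eta\mathcal K_k(x,y)\ls\frac1{V(x,y)} .$$
Hence $\sum_kK_k$ represents $T$ off the diagonal and satisfies the size bound and the regularity in $x$ required in \eqref{cz}, with $s=\eta$. Regularity in $y$ follows by considering $T^t$.
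\end{proof}

For an admissible $T$ and finite measures $\nu$, $\nu'$, the statement $T\nu=\nu'$ means that $\langle\nu',\psi_\la\rangle=\langle\nu,T^t\psi_\la\rangle$ for all $\la$. This also gives the meaning of ``$Tf\in L^1(X)$'' for $f\in L^1(X)$.

\begin{lemma}\label{upgrade}
Suppose that admissible operators $T_1,\dots,T_m$ satisfy \eqref{char} for all real finite sums of wavelets. Then \eqref{char} holds on $H^1(X)$. Moreover, if $\nu$ and all $T_j\nu$ are finite measures, then $\nu=f\,d\mu$ with $f\in H^1(X)$.
\end{lemma}

\begin{proof}
The first claim follows by taking real and imaginary parts and using density. For the second, let $\nu_n:=(P_n-P_{-n})\nu$. By \eqref{wav}, $\sum_{\la\in\Lambda_k}|\langle\nu,\phi_\la\rangle|\ls\|\nu\|$ for each $k$. So the wavelet series of $\nu_n$ converges absolutely in $H^1$. The difference $T_j\nu_n-(P_n-P_{-n})T_j\nu$ involves only levels within $2L$ of $\pm n$, so its $L^1$ norm is $O(\|\nu\|)$. By Theorem \ref{AH}(ii), the $P_k$ map finite measures into $L^1$ with uniformly bounded norms. Thus \eqref{char} gives $\|\nu\|_*=\sup_n\|\nu_n\|_*<\infty$, and Lemma \ref{H1} applies.
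\end{proof}

\subsection{The lower bound for rotated wavelets}\label{s32}

\begin{proposition}\label{rotate}
Let $T$ be admissible, let $f$ be a real finite sum of wavelets, and let $f^T$ be the part of this sum indexed by the $\la$ that $T$ rotates. Then, for all $\ep\in(0,1]$,
$$\|f^T\|_*\le\ep^{-1}\big(\|f\|_1+\|Tf\|_1\big)+C\ep\|f\|_*,$$
where $C$ is independent of $f$ and $\ep$.
\end{proposition}

\begin{proof}
Let $b$ be a real, finitely supported sequence with $\|b\|_{\Car}\le1$, supported on rotated indices. It suffices to bound $\sum b_\la\langle f,\phi_\la\rangle$.

\emph{Step 1) A unimodular function.} We define continuous functions $g_k$ with $|g_k|=1$, starting from $g_k:=1$ for very negative $k$. Given $g_k$ and $\la\in\Lambda_k$, write $ig_k(y_\la)=\alpha_\la+i\beta_\la$ with $\alpha_\la,\beta_\la$ real, and put
$$p_\la:=\ep b_\la(\alpha_\la-\beta_\la T^t)\phi_\la,\qquad p_k:=\sum_{\la\in\Lambda_k}p_\la,\qquad g_{k+1}:=g_ke^{ip_k}.$$
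The functions $p_\la$ are real. Since $\alpha_\la^2+\beta_\la^2=1$ and $(T^t)^2\phi_\la=-\phi_\la$ on the support of $b$,
\begin{equation}\label{inv}
(\alpha_\la+\beta_\la T^t)p_\la=\ep b_\la\phi_\la .
\end{equation}
For large $k$, the function $g_k=:g$ no longer depends on $k$. Summing the differences $g_{k+1}-g_k$ gives
\begin{equation}\label{expand}
g=1+\sum_\la(\alpha_\la+i\beta_\la)p_\la+\cR,\qquad\cR:=\sum_k\cR_k,
\end{equation}
where
$$\cR_k:=g_k\big(e^{ip_k}-1-ip_k\big)+i\sum_{\la\in\Lambda_k}[g_k-g_k(y_\la)]\,p_\la .$$

\emph{Step 2) The remainder satisfies $\|\cR\|_{\BMO}\ls\ep^2$.} Put
$$a_k(x):=\sum_{\la\in\Lambda_k}|b_\la|e^{-\gamma d(x,y_\la)/\delta^k},\qquad\tilde a_k:=\sum_{j\le k}\delta^{(k-j)\eta}a_j .$$
Then $a_k\le\tilde a_k\ls1$ and $\tilde a_k(x')\le e^{\gamma d(x,x')/\delta^k}\tilde a_k(x)$. By \eqref{wav}, $|p_j|\ls\ep a_j$ and, for all $x,x'\in X$,
$$|p_j(x)-p_j(x')|\ls\ep\left[\frac{d(x,x')}{\delta^j}\right]^\eta[a_j(x)+a_j(x')].$$
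Summing over $j<k$, we get
\begin{equation}\label{greg}
|g_k(x)-g_k(x')|\ls\ep\left[\frac{d(x,x')}{\delta^k}\right]^\eta[\tilde a_k(x)+\tilde a_k(x')].
\end{equation}
Take $x'=y_\la$ in \eqref{greg} and use $|p_\la(x)|\ls\ep|b_\la|e^{-3\gamma d(x,y_\la)/\delta^k}$. This yields
\begin{equation}\label{Rsize}
|\cR_k|\ls\ep^2a_k^2+\ep^2\tilde a_ka_k\ls\ep^2\tilde a_k^2 .
\end{equation}
Each term of $\cR_k$ contains two factors of order $\ep$. So the product rule, \eqref{wav}, \eqref{greg} and $\tilde a_k\ls1$ also give
\begin{equation}\label{Rreg}
|\cR_k(x)-\cR_k(x')|\ls\ep^2\left[\frac{d(x,x')}{\delta^k}\right]^\eta\qquad\text{if }d(x,x')\le\delta^k .
\end{equation}

Let $B$ be a ball of radius $r$. By \eqref{Rsize} and \eqref{Rreg}, the sum of the $\cR_k$ with $\delta^k>r$ has oscillation $O(\ep^2)$ on $B$. For the other levels, the Cauchy--Schwarz inequality gives
$$\sum_{\delta^k\le r}\tilde a_k^2\ls1+\sum_{\delta^j\le r}a_j^2
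\qquad\text{and}\qquad
a_j(x)^2\ls\sum_{\la\in\Lambda_j}|b_\la|^2e^{-\gamma d(x,y_\la)/\delta^j}.$$
Integrating over $B$ and grouping the points $y_\la$ into dyadic annuli around $B$, we find $c>0$ such that
$$\sum_{\delta^j\le r}\int_Ba_j^2\,d\mu
\ls\sum_{\delta^{k_\la}\le r}|b_\la|^2V_\la\,e^{-\gamma\dist(y_\la,B)/(2r)}
\ls\sum_{n\ge0}e^{-c2^n}\mu(2^nB)\ls\mu(B).$$
By \eqref{Rsize}, $\sum_{\delta^k\le r}\int_B|\cR_k|\,d\mu\ls\ep^2\mu(B)$. This proves the claim of Step 2).

\emph{Step 3) Conclusion.} Since $f$ has integral zero, \eqref{expand} and \eqref{inv} give
$$\langle f,\operatorname{Re}g\rangle+\langle Tf,\operatorname{Im}g\rangle
=\ep\sum_\la b_\la\langle f,\phi_\la\rangle+\langle f,\operatorname{Re}\cR\rangle+\langle Tf,\operatorname{Im}\cR\rangle .$$
The left side is at most $\|f\|_1+\|Tf\|_1$. The last two terms are $O(\ep^2\|f\|_*)$ by Step 2) and Lemmas \ref{H1} and \ref{adm}. Dividing by $\ep$ proves the proposition.
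\end{proof}

\subsection{The lower bound for a Carleson family of doublets}\label{s33}

\begin{proposition}\label{haar}
Let $\cD$ be a Carleson family of doublets of order $10$. There are numbers $\tau_Q\in[0,1]$ and a constant $C$ such that, for every real finitely supported sequence $(c_Q)_{Q\in\cD}$,
$$\sum_Q|c_Q|\le C\Big(\Big\|\sum_Qc_Qh_Q\Big\|_1+\Big\|\sum_Q\tau_Qc_Qh_Q\Big\|_1\Big).$$
\end{proposition}

\begin{proof}
Since $\cD$ is a forest, there is a \emph{level} function $\ell:\cD\to\Z$ that increases by one from parent to child. Fix an integer $N\ge2C_0A$, with $A$ as in \eqref{carl}. Let $\tau_Q:=j/N$, where $j\in\{0,\dots,N-1\}$ and $j\equiv\ell(Q)\pmod N$. Consider the $\R^2$-valued function
$$F:=\sum_Qc_Q\,(1,\tau_Q)\,h_Q .$$
The difference $\av F{Q_+}-\av F{Q_-}$ equals $c_Q(1,\tau_Q)[1/\mu(Q_+)+1/\mu(Q_-)]$. Hence
$$|c_Q|\le\mu(Q_+)|\av F{Q_+}|+\mu(Q_-)|\av F{Q_-}|,$$
and it suffices to prove that
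\begin{equation}\label{embed}
\sum_S\mu(S)|\av FS|\ls\|F\|_1,
\end{equation}
where $S$ runs over the parts of all members of $\cD$.

Let $S$ be a part of $Q$, and give it the level $\ell(Q)$. For $n\ge1$, let $\Delta_n$ be the sum of the terms of $F$ that come from the members of $\cD_n(Q)$ contained in $S$. On $S$, put $G:=\av FS+\Delta_1+\dots+\Delta_N$. Then $G=F$ on $S^\circ:=S\setminus D_{N+1}(Q)$. Define
$$\kappa(S):=\int_S|G|\,d\mu-\mu(S)|\av FS|\ge0 .$$

\emph{Step 1) We claim that}
\begin{equation}\label{local}
\mu(S)|\av FS|\ls\kappa(S)+\int_{S^\circ}|F|\,d\mu .
\end{equation}
Normalize so that $\mu(S)=1$ and $\xi:=\av FS$ is a unit vector. Let $\omega$ be the right side of \eqref{local}; we may assume $\omega\le1$. Write $v^\perp$ for the component of $v$ orthogonal to $\xi$. We have $\int_S(|G|-G\cdot\xi)\,d\mu=\kappa(S)$ and $|G^\perp|^2=(|G|-G\cdot\xi)(|G|+G\cdot\xi)$. So the Cauchy--Schwarz inequality gives $\|G^\perp\|_1\le2\sqrt\omega$. Each $\Delta_n$ with $n\le N$ is a difference of two conditional expectations of $G$, and therefore $\|\Delta_n^\perp\|_1\le4\sqrt\omega$.

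The functions $\Delta_1,\dots,\Delta_N$ take values in the $N$ lines $\R(1,j/N)$, one line each. These lines make angles at least $1/(2N)$ with one another. So all of them but at most one make an angle at least $1/(4N)$ with $\R\xi$. It follows that, for some $n_0$,
$$\|G-\xi-\Delta_{n_0}\|_{L^1(S)}\le32N^2\sqrt\omega .$$
On each doublet that contributes to $\Delta_{n_0}$, we have $\Delta_{n_0}\cdot\xi\ge0$ on one of the two parts. Off these doublets, $\Delta_{n_0}=0$. By \eqref{bal}, $|\xi+\Delta_{n_0}|\ge1$ on a subset of $S$ of measure at least $1/C_0$. On the other hand, the sets $S\cap D_n(Q)$ decrease, so \eqref{carl2} gives $\mu(S\setminus S^\circ)\le A/(N+1)\le1/(2C_0)$. Therefore
$$\omega\ge\int_{S^\circ}|G|\,d\mu\ge\frac1{2C_0}-32N^2\sqrt\omega .$$
Thus $\omega$ is bounded below by a positive constant, which proves \eqref{local}.

\emph{Step 2) Summation.} A point belongs to at most $N+1$ of the sets $S^\circ$, so $\sum_S\int_{S^\circ}|F|\,d\mu\le(N+1)\|F\|_1$. Next, put $\mathcal E(S):=\int_S|F|\,d\mu-\mu(S)|\av FS|\ge0$. Let $S'$ run over the parts contained in $S$ whose level exceeds that of $S$ by $N$. Then $G=\av F{S'}$ on each $S'$, and $G=F$ on the rest of $S$. Hence
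$$\kappa(S)=\mathcal E(S)-\sum_{S'}\mathcal E(S').$$
Consider finitely many parts whose levels are congruent modulo $N$. By telescoping, the sum of $\kappa$ over them is at most the sum of $\mathcal E$ over the maximal ones, and this is at most $\|F\|_1$. So $\sum_S\kappa(S)\le N\|F\|_1$, and \eqref{embed} follows from \eqref{local}.
\end{proof}

\section{The obstruction}\label{s4}

In this section $T_1,\dots,T_m$ are arbitrary Calder\'on--Zygmund operators with a common exponent $s$. We regard $T:=(T_1,\dots,T_m)$ as one $\C^m$-valued operator with kernel $K$. We assume that
\begin{equation}\label{cases}
\text{either }q=2,\qquad\text{or }q\text{ is even, }m=1\text{ and }T_1\text{ is real.}
\end{equation}
Section \ref{s41} describes the action of $T$ on one $q$-cluster, and Section \ref{s42} builds the counterexample to \eqref{char}.

\subsection{The action of an operator on a cluster}\label{s41}

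Let $Q$ be a $q$-cluster of order $R$. Let $E_Q$ be the operator that replaces a function by its average on each part of $Q$, and by zero off $Q$. The real functions $w=E_Qw$ of integral zero form a space of dimension $q-1$. This space contains a function $w_Q$ such that
\begin{equation}\label{eigen}
\min w_Q=-1\qquad\text{and}\qquad E_Q(Tw_Q)=\tau_Qw_Q+\sigma_Q\mathbf 1_Q\quad\text{with }\tau_Q,\sigma_Q\in\C^m .
\end{equation}
For $q=2$, the last identity is automatic. In the other case of \eqref{cases}, the map $w\mapsto E_Q(Tw)-\av{Tw}Q\mathbf 1_Q$ is a real endomorphism of a space of odd dimension, so it has a real eigenvector. By \eqref{bal}, $|w_Q|\le C_0$. Also $|\tau_Q|\ls1$, since $\tau_Q\|w_Q\|_2^2=\langle Tw_Q,w_Q\rangle$.

\begin{lemma}\label{action}
Let $Q_0\supset Q$ be a bounded Borel set, $u:=T\mathbf 1_{Q_0}$ and $v:=T^t\mathbf 1_{Q_0}$. Then $\av{|u-\av uS|}S\ls1$ for each part $S$ of $Q$, and
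$$\big\|Tw_Q-\tau_Qw_Q-w_Q(u-E_Qu)\big\|_1\ls R^{-s}\mu(Q)+\int_Q|E_Qv-\av vQ|\,d\mu .$$
The implicit constants are independent of $Q$, $Q_0$ and $R$.
\end{lemma}

\begin{proof}
Let $S$ be $Q$ or one of its parts. Then $\dist(S,X\setminus S)$ is positive and at least $\frac R2\diam S$. By \eqref{cz} and doubling, for $x,x'\in S$,
\begin{equation}\label{horm}
\int_{X\setminus S}\big[|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\big]\,d\mu(y)\ls R^{-s}.
\end{equation}
The first assertion follows from $u=T\mathbf 1_S+T\mathbf 1_{Q_0\setminus S}$, the $L^2$ bound for $T$, and \eqref{horm}.

Let $c$ be the value of $w_Q$ on a part $S$. The bounded function $w_Q-c\mathbf 1_{Q_0}$ vanishes on $S$. By \eqref{horm}, the oscillation of $Tw_Q-cu$ on $S$ is $O(R^{-s})$. Subtracting averages and using \eqref{eigen}, we get
$$Tw_Q=\tau_Qw_Q+\sigma_Q+w_Q(u-E_Qu)+O(R^{-s})\qquad\text{on }Q .$$
Since $w_Q$ has integral zero, \eqref{horm} also gives $\int_{X\setminus Q}|Tw_Q|\,d\mu\ls R^{-s}\mu(Q)$. Hence
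$$\sigma_Q\,\mu(Q)=\int_QTw_Q\,d\mu=\langle v,w_Q\rangle+O(R^{-s}\mu(Q)).$$
It remains to note that $\langle v,w_Q\rangle=\langle E_Qv-\av vQ,w_Q\rangle$.
\end{proof}

\subsection{Failure of the characterization}\label{s42}

\begin{proposition}\label{fail}
Assume \eqref{cases}. If there is no $R\ge10$ for which the $q$-clusters of order $R$ form a Carleson family, then \eqref{char} fails.
\end{proposition}

\begin{proof}
Fix a large integer $N$ and a small $\ep>0$, and choose $R$ with $R^{-s}\le\ep$. Below, $C_N$ may depend on $N$ but not on $\ep$, and all other constants are independent of both.

\emph{Step 1) Selection of clusters.} The vectors $\tau_Q$ are bounded, and a finite union of Carleson families is a Carleson family. So there are a bounded $\tau\in\C^m$ and a family $\cD$ of $q$-clusters of order $R$ such that $\cD$ is not Carleson and $|\tau_Q-\tau|\le\ep$ on $\cD$. For every integer $M$, there is then $Q_0\in\cD$ with
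\begin{equation}\label{cond}
\mu(D_M(Q_0))\ge(1-\ep)\mu(Q_0).
\end{equation}
Otherwise $\mu(D_{jM}(Q))\le(1-\ep)^j\mu(Q)$ for all $j$ and all $Q\in\cD$, and \eqref{carl} would hold with $A=M/\ep$.

Take $M$ to be a large multiple of $N$, and normalize $\mu$ so that $\mu(Q_0)=1$. Write $\cD_n:=\cD_n(Q_0)$ and $D_n:=D_n(Q_0)$, and let $u$ and $v$ be as in Lemma \ref{action}. On $Q_0$, let $\E_{2n}$ be the conditional expectation with respect to the $\sigma$-algebra generated by the members of $\cD_0,\dots,\cD_n$ and the parts of the members of $\cD_0,\dots,\cD_{n-1}$. Define $\E_{2n+1}$ by adding the parts of the members of $\cD_n$. We have $\|u\|_2+\|v\|_2\ls1$, and martingale differences are orthogonal. So, if $M/N$ is large enough in terms of $\ep$, there is $n_0\le M-N$ such that
\begin{equation}\label{window}
\|\E_iu-\E_{i'}u\|_2+\|\E_iv-\E_{i'}v\|_2\le\ep\qquad\text{for }2n_0\le i,i'\le2(n_0+N).
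\end{equation}

\emph{Step 2) The test function.} Put
$$f_0:=\mathbf 1_{Q_0},\qquad f_{n+1}:=f_n\Big(1+\sum_{Q\in\cD_{n_0+n}}w_Q\Big)\quad(0\le n<N),\qquad f:=f_N-f_0 .$$
Each $f_n$ is constant on the members of $\cD_{n_0+n}$, has integral $1$, and satisfies $0\le f_n\le C_N$. Thus $f$ is a multiple of an atom and $\|f\|_1\le2$.

Apply Lemma \ref{action} to each term of $f=\sum_{n<N}\sum_{Q\in\cD_{n_0+n}}\av{f_n}Qw_Q$. On $Q\in\cD_j$ we have $E_Q=\E_{2j+1}$ and $\av vQ=\E_{2j}v$. Let $\E:=\E_{2(n_0+N)-1}$. Then \eqref{window} gives
$$\big\|Tf-\tau f-f\,(u-\E u)\big\|_1\le C_N\ep .$$
On each part of a member of $\cD_{n_0+N-1}$, the function $f$ is constant, and the average of $|u-\E u|$ is $O(1)$ by Lemma \ref{action}. By \eqref{cond}, the rest of $Q_0$ has measure at most $\ep$. Therefore
\begin{equation}\label{upper}
\|f\|_1+\|Tf\|_1\le C+C_N\sqrt\ep .
\end{equation}

\emph{Step 3) The $H^1$ norm of $f$.} For integrable $h$, let $h^*(x)$ be the supremum of $|\av hQ|$ over the $Q\in\cD$ that contain $x$, and zero if there is none. Let $a$ be an atom for a ball $B$. If $\av aQ\ne0$, then $Q$ meets $B$ without containing it, and the isolation of $Q$ forces $Q\subset2B$. Hence $\|a^*\|_1\le C_\mu$, and so $\|h^*\|_1\le C_\mu\|h\|_{H^1}$.

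For each $n<N$ and each $Q\in\cD_{n_0+n}$ on which $f_n>0$, choose a part $S_Q$ where $w_Q=-1$. The later $f_{n'}$ vanish on $S_Q$, so all these sets are pairwise disjoint. On $S_Q$ we have $f^*\ge\av fQ=\av{f_n}Q-1$. By \eqref{bal} and \eqref{cond},
$$\|f^*\|_1\ge\frac1{C_0}\sum_{n<N}\int_{D_{n_0+n}}f_n\,d\mu-1\ge\frac N{C_0}(1-C_N\ep)-1 .$$
Choosing $\ep$ small in terms of $N$, and then letting $N\to\infty$, we see that this and \eqref{upper} contradict \eqref{char}.
\end{proof}

\section{Singular integral characterizations of $H^1(X)$}\label{s5}

We now combine Sections \ref{s3} and \ref{s4}. The general criterion is in Section \ref{s51}. Section \ref{s52} treats characterizations by one operator and gives examples.

\subsection{The criterion}\label{s51}

\begin{theorem}\label{main}
Let $(X,d,\mu)$ be a space of homogeneous type with $\mu(X)=\infty$. The following statements are equivalent.
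\begin{enumerate}
\item There are Calder\'on--Zygmund operators $T_1,\dots,T_m$ that satisfy \eqref{char}.
\item There are Calder\'on--Zygmund operators $T_1,\dots,T_m$ such that, modulo constants,
$$\BMO(X)=L^\infty(X)+T_1^tL^\infty(X)+\dots+T_m^tL^\infty(X).$$
\item There are two real Calder\'on--Zygmund operators $T_1$ and $T_2$, bounded on $H^1(X)$, such that
$$H^1(X)=\{f\in L^1(X):\ T_1f,\ T_2f\in L^1(X)\}\quad\text{and}\quad\|f\|_{H^1}\sim\|f\|_1+\|T_1f\|_1+\|T_2f\|_1 .$$
\item For all sufficiently large $R$, the doublets of order $R$ form a Carleson family.
\end{enumerate}
The operators in {\rm(iii)} can be chosen so that, if $\nu$, $T_1\nu$ and $T_2\nu$ are finite measures, then $\nu$ is absolutely continuous with density in $H^1(X)$.
\end{theorem}

\begin{proof}
The bounded map $f\mapsto(f,T_1f,\dots,T_mf)$ from $H^1$ to $(L^1)^{m+1}$ is bounded below if and only if its adjoint is onto. So (i) and (ii) are equivalent, with the same operators. Clearly (iii) implies (i). The family of doublets of order $R$ shrinks as $R$ grows, so Proposition \ref{fail} with $q=2$ shows that (i) implies (iv).

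Assume (iv). Fix $R\ge10$ such that the family $\cD$ of doublets of order $R$ is Carleson, and take $\tau_Q$ and $C$ from Proposition \ref{haar}. These do not depend on $L$. For large $L$, the doublets $Q_\la$ of Lemma \ref{solitary} belong to $\cD$. Apply Proposition \ref{haar} with $c_{Q_\la}:=c_\la\theta_\la$, and replace $\theta_\la h_{Q_\la}$ by $\phi_\la$. The error is $O(\delta^{L\eta})\sum|c_\la|V_\la$, which can be absorbed when $L$ is large. Fixing such an $L$, we obtain, for real finite sums over solitary indices,
\begin{equation}\label{sol}
\sum|c_\la|V_\la\ls\Big\|\sum c_\la\phi_\la\Big\|_1+\Big\|\sum\tau_{Q_\la}c_\la\phi_\la\Big\|_1 .
\end{equation}

Take the two pairings of Lemma \ref{pairing} and order each pair. For each pair $(\la,\la')$ of the $j$-th pairing, let
$$T_j\psi_\la:=\psi_{\la'}\qquad\text{and}\qquad T_j\psi_{\la'}:=-\psi_\la .$$
For solitary $\la$, let $T_1\psi_\la:=\tau_{Q_\la}\psi_\la$. In all other cases, let $T_j\psi_\la:=0$. Both operators are admissible, so Lemma \ref{adm} applies to them.

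Let $f$ be a real finite sum of wavelets, and put $\mathcal N:=\|f\|_1+\|T_1f\|_1+\|T_2f\|_1$. Write $f=f'+f''$, where $f''=\sum c_\la\phi_\la$ collects the solitary indices. Every other index is rotated by $T_1$ or by $T_2$, so Proposition \ref{rotate} gives
$$\|f'\|_*\le2\ep^{-1}\mathcal N+C\ep\|f\|_* .$$
By \eqref{sol} and Lemmas \ref{H1} and \ref{adm},
$$\|f''\|_*\le\sum|c_\la|V_\la\ls\|f''\|_1+\|T_1f''\|_1\ls\mathcal N+\|f'\|_* .$$
Hence $\|f\|_*\ls\ep^{-1}\mathcal N+\ep\|f\|_*$, and a small $\ep$ yields $\|f\|_*\ls\mathcal N$. Lemma \ref{upgrade} now gives (iii) and the assertion about measures.
\end{proof}

\subsection{Characterizations by one operator}\label{s52}

\begin{theorem}\label{hilbert}
Assume that $\mu(X)=\infty$ and that \eqref{up} holds. Then there is a real Calder\'on--Zygmund operator $\cH$ with $\cH^t=-\cH$ and $\cH^2=-I$ such that
$$H^1(X)=\{f\in L^1(X):\ \cH f\in L^1(X)\},\qquad\|f\|_{H^1}\sim\|f\|_1+\|\cH f\|_1,$$
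and $\BMO(X)=L^\infty(X)+\cH L^\infty(X)$ modulo constants.
\end{theorem}

\begin{proof}
By Lemmas \ref{infinite} and \ref{pairing}, for large $L$ one pairing covers $\Lambda$. Let $\cH$ rotate each pair as in the previous proof. Then $\cH$ is admissible, $\cH^t=-\cH$ and $\cH^2=-I$. In Proposition \ref{rotate} we have $f^{\cH}=f$, so a small $\ep$ gives \eqref{char} for real finite sums. Lemmas \ref{adm} and \ref{upgrade}, together with duality, complete the proof.
\end{proof}

The \emph{measure distance} of Coifman and Weiss is $\varrho(x,y):=\inf\{\mu(B):x,y\in B\}$ for $x\ne y$, the infimum being over balls, and $\varrho(x,x):=0$.

\begin{corollary}\label{normal}
On every space of homogeneous type of infinite measure, the conclusions of Theorem \ref{hilbert} hold with an operator $\cH$ whose kernel satisfies \eqref{cz} relative to $\varrho$.
\end{corollary}

\begin{proof}
By \cite[Theorem 3]{MS}, $(X,\varrho,\mu)$ is a space of homogeneous type in which every ball of radius $r$ other than a single point has measure comparable to $r$. So it satisfies \eqref{up}. Each ball for $d$ or for $\varrho$ lies in a ball of the other kind with comparable measure, so $H^1$ and $\BMO$ are unchanged.
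\end{proof}

The last theorem shows that, for kernels adapted to the given $d$, neither condition (iv) nor the second operator in Theorem \ref{main} can be dropped. For $q\in\{2,4\}$, let $X_q$ be $[0,\infty)$ with Lebesgue measure and the ultrametric $d(x,y):=2^{n^3}$, where $q^n$ is the length of the smallest interval $[jq^n,(j+1)q^n)$ containing the distinct points $x$ and $y$.

\begin{theorem}\label{examples}
Both $X_2$ and $X_4$ are non-atomic spaces of homogeneous type. On $X_2$, no finite family of Calder\'on--Zygmund operators satisfies \eqref{char}. On $X_4$, some pair of real Calder\'on--Zygmund operators satisfies \eqref{char}, but no single real one does.
\end{theorem}

\begin{proof}
The balls of $X_q$ are the $q$-adic intervals, and $B(x,2r)$ is either $B(x,r)$ or its parent. So the measure is doubling. Given $R$, every $q$-adic interval of sufficiently large length is a $q$-cluster of order $R$, and these intervals do not form a Carleson family. Proposition \ref{fail} gives both negative statements. In $X_4$, no ball is the union of two disjoint balls, so there are no doublets of order $10$. Theorem \ref{main} gives the positive statement.
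\end{proof}

\begin{remark}
The operators in Theorems \ref{main} and \ref{hilbert} are constructed from the geometry of $X$. We do not decide here whether a prescribed system, such as the Riesz transforms of a given Laplacian, satisfies \eqref{char}. Nor do we treat $H^p(X)$ for $p<1$.
\end{remark}

\end{document}
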